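\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem*{notation}{Notation}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\spl}{sp}
\DeclareMathOperator{\lf}{lf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Add}{Add}
\newcommand{\restr}{\upharpoonright}
\newcommand{\subs}{\subseteq}
\newcommand{\cat}{{}^\frown}
\newcommand{\Q}{\mathcal Q}
\numberwithin{equation}{section}
\begin{document}
\title{Square-brackets relations, Aronszajn trees, and weak compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}
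\keywords{square-brackets partition relations, weakly compact cardinal, Aronszajn tree, Halpern--L\"auchli theorem}
\subjclass{03E02, 03E35, 03E55}
\begin{abstract}
We determine, in every finite exponent, which square-brackets relations at an inaccessible cardinal imply weak compactness. There are integers $t_2=2$, $t_3=20$, $t_4=776,\dots$ such that $\kappa\rightarrow[\kappa]^n_{t_n}$ implies that an inaccessible $\kappa$ is weakly compact, while $\kappa\rightarrow[\kappa]^n_{t_n+1}$ can hold for all $n$ at an inaccessible that is not. The proof also yields the consistency of the Halpern--L\"auchli theorem at an uncountable cardinal, in all finite dimensions, from one weakly compact cardinal.
\end{abstract}
\maketitle

\section{Introduction}

Our main theorem finds, for each finite exponent, the exact number of colors at which a square-brackets relation on an inaccessible cardinal stops implying weak compactness. For triples, $\kappa\rightarrow[\kappa]^3_{20}$ implies weak compactness and $\kappa\rightarrow[\kappa]^3_{21}$ does not. One half of the result is a coloring theorem in {\sf ZFC}. The other is a forcing construction showing that this coloring cannot be improved, and it rests on a new theorem of Halpern--L\"auchli type. We fix some conventions before describing the background.

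\begin{notation}
Inaccessible means strongly inaccessible, and $\kappa$ is inaccessible unless we say otherwise.
\begin{enumerate}
\item A set is {\em small} if its cardinality is less than $\kappa$.
\item The length of a sequence $x$ is $\lh(x)$, and $x\wedge y$ is the longest common initial segment of $x$ and $y$.
\item A poset is {\em closed} if small descending sequences have lower bounds, and {\em distributive} if the intersection of a small family of dense open sets is dense. Stronger conditions are smaller, and powers $R^\mu$ have full support.
\end{enumerate}
\end{notation}

A distributive poset adds no small sequences of ground model sets, and every small subset of its generic filter has a lower bound in that filter. A closed atomless poset of size $\kappa$ is forcing equivalent to the poset $\Add(\kappa,1)$ adding a Cohen subset of $\kappa$; see \cite[\S14]{cummings}.

\begin{definition}
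The relation $\kappa\rightarrow[\kappa]^n_\theta$ says that every $c:[\kappa]^n\rightarrow\theta$ omits a color on $[H]^n$ for some $H\in[\kappa]^\kappa$. The relation $\kappa\rightarrow[\kappa]^n_{\theta,t}$ says that $H$ can be chosen so that $c$ takes at most $t$ values on $[H]^n$.
\end{definition}

With two colors we get the ordinary partition relation, which for each $n\geq2$ characterizes weak compactness. The relation weakens as $\theta$ grows. Coloring a set by its first two elements shows that $\kappa\nrightarrow[\kappa]^2_\theta$ implies $\kappa\nrightarrow[\kappa]^n_\theta$ for all $n\geq 2$.

A long line of work extracts fragments of weak compactness from these weaker relations. Todor\v{c}evi\'c~\cite{acta} showed that $\kappa\rightarrow[\kappa]^2_\kappa$ makes every stationary subset of a regular uncountable $\kappa$ reflect. Eisworth~\cite{eisworth} obtained simultaneous reflection at successors of singular cardinals: if $\mu$ is singular and $\mu^+\rightarrow[\mu^+]^2_{\mu^+}$, then for some $\theta<\mu$, any fewer than $\cf(\mu)$ stationary sets of ordinals in $\mu^+$ of cofinality at least $\theta$ reflect at a common point. Shelah~\cite{276} proved that an inaccessible $\kappa$ satisfying $\kappa\rightarrow[\kappa]^2_\omega$ is Mahlo, and Rinot~\cite{rinot} proved that $\kappa\rightarrow[\kappa]^2_\kappa$ refutes $\square(\kappa)$. In $L$, even $\kappa\rightarrow[\kappa]^2_\kappa$ implies weak compactness for regular uncountable~$\kappa$. Behind these results lies a problem that goes back to Erd\H{o}s and Hajnal~\cite{eh}; see also \cite[Chapter 8]{walks}.

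\begin{question}
For which $n$ and $\theta$ does $\kappa\rightarrow[\kappa]^n_\theta$ imply that an inaccessible cardinal $\kappa$ is weakly compact?
\end{question}

We answer this question completely. The integer $t_n$ counts the finite objects described in Definition~\ref{typedef}; the first values are $t_2=2$, $t_3=20$ and $t_4=776$.

\begin{mainthm}\leavevmode
\begin{enumerate}
\item If $\kappa$ is inaccessible and not weakly compact, then $\kappa\nrightarrow[\kappa]^n_{t_n}$ for every $n\geq2$.
\item If a weakly compact cardinal is consistent, then so is {\sf GCH} together with an inaccessible cardinal $\kappa$ which is not weakly compact and satisfies
\[
\kappa\rightarrow[\kappa]^n_{\theta,t_n}\quad\text{for all $2\leq n<\omega$ and $\theta<\kappa$.}
\]
\item The large cardinal hypothesis in (2) cannot be weakened.
\end{enumerate}
\end{mainthm}

Under {\sf GCH} every successor cardinal $\lambda$ satisfies $\lambda\nrightarrow[\lambda]^2_\lambda$~\cite{ehr}, so in that theory the same threshold applies to all regular uncountable cardinals. We prove nothing new about successors of singular cardinals, where the relations with finitely many colors are known to fail.

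\medskip
\noindent{\sf Plan of the proof}
\begin{enumerate}
\item An Aronszajn tree gives an antichain in ${}^{<\kappa}2$ whose $n$-element subsets come in $t_n$ types. Every subset of size $\kappa$ realizes all of the types.
\item If the powers of a distributive poset $R$ make $\kappa$ weakly compact, then every coloring has a system of limits indexed by finite tuples of $R$-generic filters. These limits tell us how to grow a tree, labeled by conditions in $R$, on which the color depends only on the type.
\item We add such trees for all colorings in an iteration of length $\kappa^+$. At each stage, $R$ is the poset adding branches to the earlier trees. The first tree remains Aronszajn.
\end{enumerate}
\medskip

Section~2 defines the types, and Section~3 proves the coloring theorem. Section~4 contains the theorem on limits and its application to the Halpern--L\"auchli theorem. Section~5 turns limits into canonical forms, Section~6 defines the iteration, and Section~7 assembles the pieces.

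Several ideas here have earlier sources. The types are those of D\v{z}amonja, Larson and Mitchell~\cite{dlm}, in different notation. They refine Devlin's types for the rationals, and in~\cite{dlm} they describe the partition theory of the $\kappa$-saturated linear order, building on Shelah~\cite{288}. That work assumes that $\kappa$ stays measurable after many Cohen subsets are added. Using forcing to prove Halpern--L\"auchli theorems is an idea of Harrington. Adding a tree whose generic branches restore weak compactness is Kunen's method~\cite{kunen}, although his tree is Souslin and so gives $\kappa\nrightarrow[\kappa]^2_\kappa$. The shrinking of pairs of positive sets in Section~3 follows the pattern used by Raghavan and Todor\v{c}evi\'c~\cite{rt}.

\section{Antichains and their types}

Read from the root upward, a finite antichain in a binary tree is a sequence of events: a branch splits in two, or a branch ends. At each event we also record an ordering of the branches then alive.

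\begin{definition}
A {\em letter of width $k\geq1$} consists of one of the symbols {\em split} and {\em leaf}, together with a linear order $\prec$ of $\{1,\dots,k\}$. The $\prec$-least number is the {\em source} of the letter. A split letter {\em leads to} width $k+1$, and a leaf letter leads to width $k-1$.

A {\em word of width $k$} is a finite sequence of letters in which the first has width $k$, each later one has the width to which its predecessor leads, and the last leads to width $0$. The empty word has width $0$.
\end{definition}

A word of width $k$ acts on a row of $k$ branches, numbered from left to right. A split letter replaces its source by two adjacent branches, and a leaf letter deletes its source. Only finitely many words have at most $n$ leaf letters. In a word of width $1$, any two branches alive at the same time were {\em separated} by a unique earlier split letter.

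\begin{definition}\label{typedef}
An {\em $n$-type} is a word of width $1$ with $n$ leaf letters, in which each letter satisfies the following: if $u$ and $v$ are branches other than the source, and $u$ was separated from the source before $v$ was, then $u\prec v$. The number of $n$-types is $t_n$.
\end{definition}

Thus a letter may order arbitrarily only those branches which left its source together. Clearly $t_2=2$. With three branches alive there are four letters of each kind, so three branches can be deleted in $8$ ways and $t_3=2\cdot8+2\cdot2=20$. Four branches can be deleted in $80$ or $64$ ways, according to their shape. Hence three branches with one split remaining can be finished in $2\cdot80+2\cdot64+4\cdot20=368$ ways, and $t_4=2\cdot368+2\cdot20=776$.

Fix a well-order $<_\alpha$ of ${}^\alpha2$ for each $\alpha<\kappa$. For $d\in{}^\alpha2$, let $\sqsubset_d$ be the well-order of ${}^\alpha2$ which puts $d$ first, orders the other nodes $y$ by increasing $\lh(y\wedge d)$, and breaks ties by $<_\alpha$. If $s\subs{}^\alpha2$ is finite and $d\in s$, the lexicographic order identifies $s$ with $\{1,\dots,|s|\}$, and $\sqsubset_d$ then determines a split letter $\spl(s,d)$ and a leaf letter $\lf(s,d)$.

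\begin{definition}
A set $A\subs{}^{<\kappa}2$ is {\em diagonal} if its members are pairwise incomparable and distinct members of $A^\wedge=\{x\wedge y:x,y\in A\}$ have distinct lengths.

Suppose $a$ is diagonal and $|a|=n$. List $a^\wedge$ by increasing length as $d_1,\dots,d_{2n-1}$, and put
\[
s_i=\{x\restr\lh(d_i):x\in a,\ \lh(x)\geq\lh(d_i)\}.
\]
Then $\tp(a)$ is the word whose $i$th letter is $\lf(s_i,d_i)$ if $d_i\in a$, and $\spl(s_i,d_i)$ otherwise.
\end{definition}

The definition of $\sqsubset_d$ ensures that $\tp(a)$ is an $n$-type.

\section{Aronszajn trees and a coloring theorem}

This section is devoted to the first part of the Main Theorem.

\begin{theorem}\label{lower}
If $\kappa$ is inaccessible and not weakly compact, then $\kappa\nrightarrow[\kappa]^n_{t_n}$ for all $n\geq2$.
\end{theorem}

If $\kappa$ is not Mahlo, then $\kappa\nrightarrow[\kappa]^2_\omega$ by the theorem of Shelah quoted above, and we are done. So assume that $\kappa$ is Mahlo and not weakly compact.

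\begin{lemma}
There is a diagonal set $A$ of size $\kappa$ whose downward closure $T$ has no branch of length $\kappa$.
\end{lemma}
\begin{proof}
Let $S\subs{}^{<\kappa}2$ be a downward closed $\kappa$-Aronszajn tree, and let $\xi:S\rightarrow\kappa$ be an injection giving smaller values to shorter nodes. For $t\in S$ define $a_t$ of length $3\xi(t)+2$ by
\[
a_t(3\xi(t))=1,\qquad a_t(3\xi(t\restr\alpha)+1)=t(\alpha)\quad(\alpha<\lh(t)),
\]
with all other values $0$. Suppose $t\neq t'$ and $s=t\wedge t'$. Then $a_t\wedge a_{t'}$ has length $3\xi(s)$ if $s\in\{t,t'\}$, and $3\xi(s)+1$ otherwise. In both cases this node is determined by its length, so $A=\{a_t:t\in S\}$ is diagonal.

For each $\alpha<\kappa$ there is $\beta<\kappa$ such that $a_t\restr\beta$ determines $t\restr\alpha$ whenever $\lh(a_t)\geq\beta$. A cofinal branch through $T$ would therefore give one through~$S$.
\end{proof}

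We color $[A]^n$ by $\tp$. Fix $B\subs A$ of size $\kappa$; our task is to realize every $n$-type in $B$. The next lemma provides a notion of largeness that works for both kinds of letter.

\begin{lemma}\label{ideal}
There are a set $\Omega$, a proper $\kappa$-complete ideal on $\Omega$, and for each $z\in\Omega$ a set $N_z$ and nodes $d_z\subs w_z\in B$, with the properties below. For positive $Z\subs\Omega$ we write
\[
T(Z)=\{u\in T:\{z\in Z:u\subs w_z\}\text{ is positive}\}.
\]
\begin{enumerate}
\item If $x\in H(\kappa^+)$ and $\beta<\kappa$, then $x\in N_z$ and $\lh(d_z)>\beta$ for almost all $z$.
\item A function $f$ on a positive set with $f(z)\in N_z$ is constant on a positive set.
\item If $Z$ is positive, then $d_z\cat0,\,d_z\cat1\in T(Z)$ for almost all $z\in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the set of small $M\prec H(\kappa^+)$ such that $T\in M$, the set $\delta_M=M\cap\kappa$ is an inaccessible cardinal, $|M|=\delta_M$, and $[M]^{<\delta_M}\subs M$. Then $E$ is stationary in $[H(\kappa^+)]^{<\kappa}$. Indeed, inside any club we can build a continuous chain $\langle M_\alpha:\alpha<\kappa\rangle$ of elementary submodels containing $T$ with $\mathcal P(M_\alpha)\subs M_{\alpha+1}$, and $M_\delta\in E$ for every inaccessible $\delta$ in some club of $\kappa$.

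For $M\in E$ choose $w_M\in B$ of length at least $\delta_M$, and write $M$ as a continuous increasing union of sets $N^M_i$ ($i<\delta_M$) of size less than $\delta_M$. Let $\Omega$ consist of the pairs $z=(M,i)$ with $M\in E$ and $i<\delta_M$, and put $N_z=N^M_i$ and $w_z=w_M$. Call $Z$ positive if, for stationarily many $M$, the set $\{i:(M,i)\in Z\}$ is stationary in $\delta_M$. This defines a proper $\kappa$-complete ideal. Property (2) follows by pressing down first in $\delta_M$ and then in $E$.

To define $d_z$, let $U$ be the intersection of $T$ with all those downward closed trees in $N_z$ which contain $w_M\restr\alpha$ for every $\alpha<\delta_M$. Then $U\in M$. We claim that for some $\alpha\in[i,\delta_M)$, both immediate successors of $w_M\restr\alpha$ are in $U$. If not, then $U$ has exactly one node extending $w_M\restr i$ on each level in $[i,\delta_M)$. Since $w_M\restr i\in M$, the same is true on all levels in $[i,\kappa)$, and $T$ has a cofinal branch. So we may let $d_z=w_M\restr\alpha$ for such an $\alpha$, and (1) is clear.

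For (3), note that almost all $(M,i)\in Z$ satisfy $w_M\restr\alpha\in T(Z)$ for every $\alpha<\delta_M$. Otherwise, pressing down in $E$ would give a node $u\notin T(Z)$ for which $\{z\in Z:u\subs w_z\}$ is positive. Almost all $z$ also satisfy $T(Z)\in N_z$. For such $z$, the tree $U$ above is contained in $T(Z)$.
\end{proof}

By (1) and $\kappa$-completeness, $T(Z)$ has nodes on every level. Let $\rk_\alpha$ be the rank function of $<_\alpha$, and define
\[
\rho_\alpha(U)=\sup\{\rk_\alpha(u)+1:u\in U\cap{}^\alpha2\}.
\]
For positive $Z$ and $Y$, write $Z\rhd Y$ if for every $z\in Z$ and $\alpha\in\{\lh(d_z),\lh(w_z)\}$, the function $\rho_\alpha$ is constant on
\[
\mathcal U_z(Y)=\{T(Y'):Y'\subs Y\text{ is positive}\}\cap N_z.
\]
This relation persists when either set is shrunk.

\begin{lemma}\label{stable}
Any positive sets $Z$ and $Y$ have positive subsets $Z'$ and $Y'$ with $Z'\rhd Y'$.
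\end{lemma}
\begin{proof}
For almost all $z$, the set $\mathcal U_z(Y)$ contains $T(Y)$. Choose $U_z\in\mathcal U_z(Y)$ for which the pair $(\rho_{\lh(d_z)}(U_z),\rho_{\lh(w_z)}(U_z))$ is lexicographically least. On a positive $Z'\subs Z$, the tree $U_z$ has a constant value $T(Y')$, where $Y'\subs Y$. If $z\in Z'$ and $U\in\mathcal U_z(Y')$, then $U\subs U_z$. Neither coordinate of the pair increases on passing to $U$, so by minimality neither changes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $\tau$ be an $n$-type. We read $\tau$ one letter at a time. Each live branch $v$ will carry a node $s_v$ and a positive set $Z_v$ with $s_v\subs w_z$ for all $z\in Z_v$. The nodes of the live branches will be pairwise incomparable and in lexicographic order. As time passes, nodes are extended and sets are shrunk. The initial branch carries the empty node and $\Omega$.

Suppose the next letter has source $x$ and order $\prec$. By Lemma~\ref{ideal}, choose $z\in Z_x$ such that $N_z$ contains all the trees $T(Z_v)$, the node $d_z$ is longer than all nodes chosen so far, and $d_z\cat0,\,d_z\cat1\in T(Z_x)$. Let $e=w_z$ for a leaf letter and $e=d_z$ for a split letter, and put $\alpha=\lh(e)$.

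Divide the branches other than $x$ into classes, according to the letter that separated them from $x$. At that letter we will have produced sets $Z\rhd Y$ such that $Z_x\subs Z$ and $Z_v\subs Y$ for all $v$ in the class. Hence $\rho_\alpha(T(Z_v))$ is constant on the class. The $\alpha$th levels of these trees are nonempty and pairwise disjoint, so if the class has more than one member, the constant value is a limit ordinal. We can therefore choose nodes $s'_v\in T(Z_v)\cap{}^\alpha2$, one after another, so that $<_\alpha$ agrees with $\prec$ on each class. Since $\tau$ is a type, $\sqsubset_e$ and $\prec$ also agree between different classes.

Replace $s_v$ by $s_v'$, and $Z_v$ by $\{z'\in Z_v:s'_v\subs w_{z'}\}$. For a leaf letter, set $e$ aside. For a split letter, give the two new branches the nodes $e\cat0$ and $e\cat1$ and the corresponding positive subsets $Y_0,Y_1$ of $Z_x$. Then shrink these by two applications of Lemma~\ref{stable}, so that $Y_0\rhd Y_1$ and $Y_1\rhd Y_0$.

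The $n$ nodes set aside form a set $a\subs B$. The members of $a^\wedge$ are exactly the chosen nodes $e$, and by construction $\tp(a)=\tau$.
\end{proof}

\section{Limits along generic filters}

We now prove the theorem on which the consistency result depends. Informally, it says that limits of objects defined from several generic filters can be chosen so that each limit depends only on the filters involved.

\begin{definition}
A poset $R$ of size at most $\kappa$ is {\em suitable} if for $0<\mu<\kappa$ the power $R^\mu$ is distributive and forces that $\kappa$ is weakly compact.
\end{definition}

A suitable $R$ remains suitable after forcing with $R$, since $R\times R^\mu\cong R^{1+\mu}$. We write a generic filter for $R^\mu$ as $\langle g_y:y<\mu\rangle$. If $F$ is an $R^k$-name and $\bar y=(y_1<\dots<y_k)$, then $F[\bar y]$ is the value of $F$ at $g_{y_1}\times\dots\times g_{y_k}$. We allow $k=0$, in which case $F$ is a ground model object.

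\begin{definition}
Fix a nonempty set $X$ and $2\leq\theta<\kappa$. A {\em $k$-ary problem} is an $R^k$-name $F$ for a function $X\times I\rightarrow\theta$, where $I$ is a ground model set of size at most $\kappa$. A {\em limit} for $F$ is an $R^k$-name $F^*$ for a function $I\rightarrow\theta$.

A finite list of problems $F_j$ with limits $F_j^*$, of arities $k_j$ and with index sets $I_j$, is {\em coherent} if the following holds. For all $\mu<\kappa$ and small $J_j\subs I_j$, the poset $R^\mu$ forces that some $z\in X$ satisfies
\begin{equation}\label{coh}
F_j[\bar y](z,\iota)=F_j^*[\bar y](\iota)\quad\text{for all $j$, all $\bar y\in[\mu]^{k_j}$ and all $\iota\in J_j$.}
\end{equation}
\end{definition}

For example, take a family of at most $\kappa$ subsets of $X$, any small number of which have a common point. Its membership relation is a $0$-ary problem, and with the constant limit $1$ it forms a coherent list. We say that a list beginning this way {\em starts with} the family.

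\begin{theorem}\label{limit}
Suppose $\kappa$ is weakly compact and $R$ is suitable. Given a coherent list and a $k$-ary problem $F$, there is a limit $F^*$ such that the list remains coherent when $(F,F^*)$ is added.
\end{theorem}
\begin{proof}
We argue by induction on $k$, simultaneously in $V$ and in its extensions by finite powers of $R$, all of which satisfy the hypotheses. Let $I$ be the index set of $F$. The first step produces a limit that depends on conditions instead of filters.

\begin{claim}\label{c1}
There is $\pi:R^k\times I\rightarrow\theta$ with the following property. For all $\mu<\kappa$, all $\vec r\in R^\mu$, and all small $J\subs I$ and $J_j\subs I_j$, there are $\vec s\leq\vec r$ and $z\in X$ such that $\vec s$ forces both (\ref{coh}) and
\[
F[\bar y](z,\iota)=\pi(r_{y_1},\dots,r_{y_k},\iota)\quad\text{for all $\bar y\in[\mu]^k$ and $\iota\in J$.}
\]
\end{claim}
\begin{proof}
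Write $R$, $I$ and the $I_j$ as increasing unions of small sets $R(\beta)$, $I(\beta)$ and $I_j(\beta)$, for $\beta<\kappa$. Consider the functions $R(\beta)^k\times I(\beta)\rightarrow\theta$ which have the required property for $\mu\leq\beta$, $\vec r\in R(\beta)^\mu$, $J=I(\beta)$ and $J_j=I_j(\beta)$. Under restriction they form a tree with small levels. By the tree property, it suffices to show that level $\beta$ is nonempty.

Take a large $\lambda<\kappa$ and well-order $\lambda\times R(\beta)$, comparing first coordinates first. In the power of $R$ indexed by this set, consider the condition with value $r$ at $(\nu,r)$. By coherence and distributivity, there are $z\in X$ and an extension $\vec s^{\,*}$ of this condition which forces (\ref{coh}) and decides $F[\bar y](z,\iota)$ for all $\bar y$ and all $\iota\in I(\beta)$. Color $\nu_1<\dots<\nu_k$ by the function sending $(r_1,\dots,r_k,\iota)$ to the value decided for
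\[
F[(\nu_1,r_1),\dots,(\nu_k,r_k)](z,\iota).
\]
The number of colors is small and independent of $\lambda$. By the Erd\H{o}s--Rado theorem, if $\lambda$ is large enough there is a homogeneous set $\{\nu_y:y<\beta\}$, listed in increasing order. Its color is on level $\beta$: given $\vec r$, use $z$ and $s_y=s^*_{(\nu_y,r_y)}$.
\end{proof}

If $k=0$, then $F^*=\pi$ works. Suppose $k>0$. The second step replaces conditions by filters, one variable at a time.

\begin{claim}\label{c2}
There is a limit $F^*$ with the following property. If $J\subs I$ is small and $\vec p\in R^\mu$ decides $F^*[\bar y](\iota)$ for all $\bar y\in[\mu]^k$ and $\iota\in J$, then there is $\vec r\leq\vec p$ such that the decided values are $\pi(r_{y_1},\dots,r_{y_k},\iota)$.
\end{claim}
\begin{proof}
For $j=k,k-1,\dots,0$ we define an $R^{k-j}$-name $\pi_j$ for a function $R^j\times I\rightarrow\theta$, beginning with $\pi_k=\pi$. At the same time we build an $R$-name for a coherent list in the extension $V[g]$. The underlying set of this list is $g$, and it starts with the family of sets $\{z\in g:z\leq r\}$ for $r\in g$.

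Suppose $j\geq1$ and $\pi_j$ is given. In $V[g]$, regard $\pi_j(r_1,\dots,r_{j-1},z,\iota)$ as a problem in the variable $z\in g$, with index set $R^{j-1}\times I$. Its arity is $k-j<k$, so by induction we can add it to the list with some limit. Viewed from $V$, that limit is an $R\times R^{k-j}$-name, which we take as $\pi_{j-1}$. Finally, let $F^*=\pi_0$.

Let $\langle g_y:y<\mu\rangle$ be generic and contain $\vec p$. We choose $r_y\in g_y$ by recursion on $y$. The filters with index above $y$ are generic over $V[g_y]$. By coherence of the list in $V[g_y]$, we can choose $r_y\leq p_y$ so that
\begin{multline*}
\pi_j[y_{j+1},\dots,y_k](r_{y_1},\dots,r_{y_{j-1}},r_y,\iota)\\
=\pi_{j-1}[y,y_{j+1},\dots,y_k](r_{y_1},\dots,r_{y_{j-1}},\iota)
\end{multline*}
whenever $1\leq j\leq k$, $\iota\in J$ and $y_1<\dots<y_{j-1}<y<y_{j+1}<\dots<y_k$. This involves only a small set of indices. For each $\bar y$, the $k$ relevant equations combine to give $\pi(r_{y_1},\dots,r_{y_k},\iota)=F^*[\bar y](\iota)$. By distributivity, $\vec r\in V$.
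\end{proof}

To finish, fix $\mu$, $J$ and the $J_j$. Any condition in $R^\mu$ extends to some $\vec p$ as in Claim~\ref{c2}. Take $\vec r\leq\vec p$ from that claim, and then $\vec s\leq\vec r$ and $z$ from Claim~\ref{c1}. The condition $\vec s$ forces that $z$ works for the longer list, and such conditions are dense.
\end{proof}

We pause for an application that is not needed later. Call a downward closed $T\subs{}^{<\kappa}\kappa$ {\em regular} if it is nonempty, has small levels $T(\alpha)$, is closed under unions of small chains, and has two incomparable nodes above each node. The conclusion below is the dense-matrix form of the Halpern--L\"auchli theorem at $\kappa$. Its consistency is due to Shelah~\cite{288}, and Dobrinen and Hathaway~\cite{dh} obtained it in dimension $d$ from a $(\kappa+d)$-strong cardinal; see also~\cite{zhang,ds}. The hypothesis of Theorem~\ref{hl} can be forced from a weakly compact cardinal, as we recall in Section~7.

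\begin{theorem}\label{hl}
Suppose $\kappa$ is weakly compact and remains so after forcing with $\Add(\kappa,1)$. Let $T_0,\dots,T_{d-1}$ be regular, let $\theta<\kappa$, and let
\[
c:\bigcup_{\alpha<\kappa}\prod_{j<d}T_j(\alpha)\rightarrow\theta.
\]
There are nodes $u_j\in T_j$ and a color $i$ with the following property. For all large $\beta<\kappa$, there are $\alpha\geq\beta$ and sets $X_j\subs T_j(\alpha)$ such that $c$ has constant value $i$ on $\prod_jX_j$, and every node of $T_j(\beta)$ above $u_j$ has an extension in $X_j$.
\end{theorem}
\begin{proof}
The poset $R=\prod_jT_j$ is suitable, because its small powers are closed, atomless and of size $\kappa$. Let $X=\kappa$ and start a list with the final segments of $\kappa$. Add the $d$-ary problem $F(\alpha)=c(b_0\restr\alpha,\dots,b_{d-1}\restr\alpha)$, where $b_j$ is the branch through $T_j$ given by the $j$th filter. Let $(r_0,\dots,r_{d-1})\in R^d$ force that its limit is $i$, and let $u_j=r_j(j)$.

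Given a large $\beta$, let $B_j$ be the set of nodes of $T_j(\beta)$ above $u_j$. Well-order the disjoint union of the $B_j$ with $B_0$ first, then $B_1$, and so on. To $v\in B_j$ assign the condition obtained from $r_j$ by replacing $u_j$ with $v$. Force below the resulting condition, and let $b^v$ be the branch through $T_j$ added at the index $v\in B_j$. Coherence gives $\alpha\geq\beta$ such that the sets $X_j=\{b^v\restr\alpha:v\in B_j\}$ are as required. These sets belong to $V$.
\end{proof}

\section{Arrays and a canonical form}

In this section we work in a model $W$ with a suitable poset $R$; here $\kappa$ need not be weakly compact. We also assume that $R$ is {\em duplicating}: whenever $g$ is $R$-generic and $r\in R$, the model $W[g]$ contains a pair $(h_0,h_1)$ which is $R^2$-generic over $W$ and satisfies $r\in h_0\cap h_1$.

\begin{definition}
An {\em array} of height $\delta<\kappa$ is a pair $(L,\ell)$ with $\emptyset\neq L\subs{}^\delta2$ and $\ell:L\rightarrow R$. We call $\ell(x)$ the {\em label} of the node $x$. A {\em subarray} is a restriction to a nonempty set of nodes. For an array $(L',\ell')$ of height at least $\delta$, we write $(L',\ell')\leq(L,\ell)$ if
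\[
\{y\restr\delta:y\in L'\}=L\quad\text{and}\quad\ell'(y)\leq\ell(y\restr\delta)\text{ for all }y\in L'.
\]
To {\em pad} an array is to append zeros to all of its nodes.
\end{definition}

\begin{definition}
A {\em scheme} over $R$ is a set $\Q$ of arrays, called {\em valid}, such that:
\begin{enumerate}
\item[(S1)] Arrays with one node are valid, and an array is valid if and only if all its finite subarrays are.
\item[(S2)] If $q$ is valid, $q'\leq q$, and each node of $q$ has exactly one extension in $q'$, then $q'$ is valid.
\item[(S3)] If $x$ is a node of a valid $q$, there is a valid $q'\leq q$ in which $x$ has at least two extensions.
\end{enumerate}
A set $K\subs\Q$ in a generic extension of $W$ is {\em fully generic} if it is upward closed in $\Q$, meets every dense open subset of $\Q$ lying in $W$, and contains a lower bound for each of its small subsets.
\end{definition}

\begin{theorem}\label{canon}
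Let $c:[\kappa]^n\rightarrow\theta$ belong to $W$, where $n\geq2$ and $2\leq\theta<\kappa$. There is a scheme $\Q\in W$ over $R$ with the following property. In any generic extension where $\kappa$ is regular and $\Q$ has a fully generic subset, there are an increasing sequence $\langle\gamma_\nu:\nu<\kappa\rangle$ in $\kappa$ and a diagonal set $\{a_\nu:\nu<\kappa\}$ such that $c(\{\gamma_{\nu_1},\dots,\gamma_{\nu_n}\})$ depends only on $\tp(\{a_{\nu_1},\dots,a_{\nu_n}\})$.
\end{theorem}

The proof occupies the remainder of the section. Only words with at most $n$ leaf letters will be used. For a word $\tau$ of width $k$ with $n-m$ leaf letters, we define an $R^k$-name $F_\tau$ for a function $\kappa^m\rightarrow\theta$. It predicts the final color when $m$ ordinals have been chosen and $k$ branches are left to follow~$\tau$.

For the empty word, $F_\emptyset$ is $c$ on increasing $n$-tuples and $0$ elsewhere. We continue by recursion on the length of the word, building $R$-names for two coherent lists in $W[g]$, where Theorem~\ref{limit} is available.
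\begin{itemize}
\item The {\em leaf list} has underlying set $\kappa$ and starts with the final segments of $\kappa$.
\item The {\em split list} has as its underlying set the pairs $(h_0,h_1)\in W[g]$ that are $R^2$-generic over $W$. It starts with the sets $\{(h_0,h_1):r\in h_0\cap h_1\}$ for $r\in g$. This is allowed because $R$ is distributive and duplicating.
\end{itemize}

Consider a word $o\tau$ whose first letter $o$ has width $k$, order $\prec$ and source $i$. Treat $g$ as $g_i$. We define a $(k-1)$-ary problem in $W[g]$, whose arguments are the filters $g_j$ for $j\neq i$, {\em listed in the order $\prec$}. If $o$ is a leaf letter, the problem is
\[
(\gamma,\bar\gamma)\mapsto F_\tau[g_1,\dots,g_{i-1},g_{i+1},\dots,g_k](\bar\gamma\cat\gamma).
\]
If $o$ is a split letter, it is
\[
((h_0,h_1),\bar\gamma)\mapsto F_\tau[g_1,\dots,g_{i-1},h_0,h_1,g_{i+1},\dots,g_k](\bar\gamma).
\]
The second expression makes sense because the $g_j$ with $j\neq i$ are generic over $W[g]\supseteq W[h_0,h_1]$. Add the problem to the appropriate list, and let $F_{o\tau}[g_1,\dots,g_k]$ be its limit.

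When the filters are indexed by a set $L\subs{}^\delta2$ and $s\subs L$ is finite, $F_\tau[s]$ is evaluated with $s$ in lexicographic order. The equations below are asserted for all words $\tau$ for which both sides are defined.

\begin{lemma}\label{moves}
Let $x\in L\subs{}^\delta2$, and let $\langle g_y:y\in L\rangle$ be $R^L$-generic over $W$.
\begin{enumerate}
\item There is $\gamma\in[\delta,\kappa)$ such that for all finite $s\subs L$ containing $x$ and all tuples $\bar\gamma$ from $\delta$,
\begin{equation}\label{leafeq}
F_\tau[s\setminus\{x\}](\bar\gamma\cat\gamma)=F_{\lf(s,x)\tau}[s](\bar\gamma).
\end{equation}
\item For each $r\in g_x$ there is a pair $(h_0,h_1)\in W[g_x]$, generic over $W$ and with $r\in h_0\cap h_1$, such that for all $s$ and $\bar\gamma$ as in (1),
\[
F_\tau[s;h_0,h_1](\bar\gamma)=F_{\spl(s,x)\tau}[s](\bar\gamma).
\]
On the left, the two filters $h_0,h_1$ take the place of $g_x$.
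\end{enumerate}
\end{lemma}
\begin{proof}
List the filters $g_y$ for $y\neq x$ in the well-order $\sqsubset_x$. This sequence is generic over $W[g_x]$, and both statements are instances of the coherence of the two lists.
\end{proof}

We can now define the scheme. An array $(L,\ell)$ is valid if it satisfies two requirements.
\begin{enumerate}
\item[(V1)] Among the meets of pairs of distinct nodes of $L$, at most one has any given length.
\item[(V2)] Suppose $s\subs L$ is finite with $|s|\geq2$, and $d=y_0\wedge y_1$ is the longest meet of two distinct members of $s$. Put $\alpha=\lh(d)$ and $o=\spl(\{y\restr\alpha:y\in s\},d)$. Then $\ell\restr s$ forces
\[
F_\tau[s](\bar\gamma)=F_{o\tau}[s\setminus\{y_0\}](\bar\gamma)=F_{o\tau}[s\setminus\{y_1\}](\bar\gamma)
\]
for all tuples $\bar\gamma$ from $\alpha$.
\end{enumerate}
By (V1), the letter $o$ in (V2) has width $|s|-1$.

\begin{lemma}
The valid arrays form a scheme.
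\end{lemma}
\begin{proof}
Properties (S1) and (S2) are immediate. For (S3), let $(L,\ell)$ be valid of height $\delta$, and let $x\in L$. After strengthening the labels, we may assume that $\ell$ decides $F_\tau[s](\bar\gamma)$ for all $\tau$, all finite $s\subs L$ and all $\bar\gamma$ from $\delta$. Each such value is then decided by $\ell\restr s$.

Take a generic filter containing $\ell$ and apply Lemma~\ref{moves}(2) with $r=\ell(x)$. Let $L'=\{y\cat0:y\in L\}\cup\{x\cat1\}$. Assign $h_0$ to $x\cat0$, assign $h_1$ to $x\cat1$, and assign $g_y$ to each other node $y\cat0$. This gives an $R^{L'}$-generic filter over $W$ containing the inherited labels. Choose $\ell'$ in it, below the inherited labels, deciding all $F_\tau[s](\bar\gamma)$ for $s\subs L'$ and $\bar\gamma$ from $\delta$.

The only new meet is $x$, so (V1) holds. Requirement (V2) is inherited unless $s$ contains both $x\cat0$ and $x\cat1$. In that case, all three values in (V2) equal the value that $\ell$ decided for $F_{o\tau}[\{y\restr\delta:y\in s\}](\bar\gamma)$. For the first this is Lemma~\ref{moves}(2), and for the other two it holds because the labels are inherited.
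\end{proof}

A {\em marker} is a triple $(q,x,\gamma)$ such that $q=(L,\ell)$ is a valid array of some height $\delta\leq\gamma$, we have $|L|\geq2$ and $x\in L$, and $\ell$ forces all the equations (\ref{leafeq}). Its {\em remainder} is the valid array obtained by deleting $x$ and padding to height $\gamma+1$.

Below any valid $p$ there is a marker for which both the array and the remainder extend $p$. To see this, use (S3) to give some node of $p$ two extensions, let $x$ be one of them, and strengthen the labels to force the conclusion of Lemma~\ref{moves}(1) for a particular $\gamma$.

\begin{proof}[Proof of Theorem~\ref{canon}]
Let $K$ be fully generic. By the preceding paragraph, we can recursively choose markers $(q_\nu,a_\nu,\gamma_\nu)$ for $\nu<\kappa$, with remainders $q'_\nu\in K$, such that $q_\nu\leq q'_\mu$ whenever $\mu<\nu$. Write $q_\nu=(L_\nu,\ell_\nu)$. For $\mu<\nu$ we have $\lh(a_\mu)\leq\gamma_\mu<\lh(a_\nu)$, and
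\begin{equation}\label{labels}
a_\nu\restr\lh(a_\mu)\in L_\mu\setminus\{a_\mu\},\qquad \ell_\nu(a_\nu)\leq\ell_\mu(a_\nu\restr\lh(a_\mu)).
\end{equation}
The padding in $q'_\mu$ ensures that
\begin{equation}\label{gap}
\text{no meet of two distinct $a_\nu$ has length in $[\lh(a_\mu),\gamma_\mu]$.}
\end{equation}
If two such meets have the same length, then both are meets of nodes of $L_\mu$, where $\mu$ is the least index involved, so they are equal by (V1). Thus $\{a_\nu:\nu<\kappa\}$ is diagonal.

Let $\tau$ be an $n$-type, so that $F_\tau$ is an $R$-name for a single color. The first letter of $\tau$ is the unique split letter of width $1$. By (V2), for distinct $y,y'\in L_0$ the pair $(\ell_0(y),\ell_0(y'))$ forces $F_\tau[y]=F_\tau[y']$. It follows that all labels of $q_0$ decide $F_\tau$, with a common value $v(\tau)$. By (\ref{labels}), every $\ell_\nu(a_\nu)$ forces $F_\tau=v(\tau)$.

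Now fix $\nu_1<\dots<\nu_n$, and let $a=\{a_{\nu_1},\dots,a_{\nu_n}\}$ and $\tau=\tp(a)$. Take filters $g_1,\dots,g_n$, mutually generic over $W$, with $\ell_{\nu_j}(a_{\nu_j})\in g_j$. Read $\tau$ from left to right. At each stage, represent every live branch by the longest member $a_{\nu_j}$ of $a$ above it, and assign it the filter $g_j$. Consider the value
\[
F_\sigma[\text{filters of the live branches}](\gamma_{\nu_1},\dots,\gamma_{\nu_m}),
\]
where $\sigma$ is the unread part of $\tau$ and $m$ leaf letters have been read. At the start this value is $v(\tau)$, and at the end it is $c(\{\gamma_{\nu_1},\dots,\gamma_{\nu_n}\})$. We check that no letter changes it.

At the leaf letter for $a_{\nu_{m+1}}$, restrict the representatives to $\lh(a_{\nu_{m+1}})$. By (\ref{labels}), we obtain distinct nodes of $L_{\nu_{m+1}}$ whose labels lie in the assigned filters. The ordinals $\gamma_{\nu_1},\dots,\gamma_{\nu_m}$ are below $\lh(a_{\nu_{m+1}})$, so (\ref{leafeq}) for this marker applies.

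At a split letter with node $d$, take the representatives just after the split. Let $a_\mu$ be the shortest of them, and restrict them all to $\lh(a_\mu)$. We obtain a set $s\subs L_\mu$ whose longest meet is $d$, and again its labels lie in the assigned filters. The representatives before the split are obtained by dropping one of the two above $d$. By (\ref{gap}), the ordinals $\gamma_{\nu_1},\dots,\gamma_{\nu_m}$ are below $\lh(d)$, so (V2) for $q_\mu$ applies.

Hence $c(\{\gamma_{\nu_1},\dots,\gamma_{\nu_n}\})=v(\tp(a))$.
\end{proof}

\section{Defining the forcing}

Assume in this section that {\sf GCH} holds and that $\Add(\kappa,1)$ forces $\kappa$ to be weakly compact. By recursion on $\xi\leq\kappa^+$ we define a poset $P_\xi$ and a $P_\xi$-name for a poset $R_\xi$. For $\xi<\kappa^+$ we also choose a $P_\xi$-name $\dot\Q_\xi$ for a scheme over $R_\xi$. The results of this section hold for any choice of the schemes.

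\begin{definition}
A condition $p\in P_\xi$ consists of a height $\delta^p<\kappa$, a small support $u^p\subs\xi$, and pairs $p(\eta)=(L^p_\eta,\ell^p_\eta)$ for $\eta\in u^p$. Its restriction $p\restr\eta$ has the same height and has support $u^p\cap\eta$. A {\em selector} for $p$ is a small function $r$, with domain contained in $u^p\times\kappa$, such that $r(\eta,i)\in L^p_\eta$. For each $\eta\in u^p$ we require:
\begin{enumerate}
\item $\emptyset\neq L^p_\eta\subs{}^{\delta^p}2$;
\item $\ell^p_\eta$ assigns a selector for $p\restr\eta$ to each member of $L^p_\eta$;
\item $p\restr\eta$ belongs to $P_\eta$ and forces $p(\eta)\in\dot\Q_\eta$.
\end{enumerate}
We write $r'\leq r$ if $r'(\eta,i)$ is defined and extends $r(\eta,i)$ whenever the latter is defined. We write $q\leq p$ if $\delta^q\geq\delta^p$, $u^q\supseteq u^p$, and $q(\eta)\leq p(\eta)$ as arrays for all $\eta\in u^p$.

If $G$ is generic and $\eta<\xi$, let $T_\eta$ be the downward closure of the union of the sets $L^p_\eta$ for $p\in G$. The poset $R_\xi$ consists of the small functions $r$ with domain contained in $\xi\times\kappa$ and $r(\eta,i)\in T_\eta$, ordered as above.
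\end{definition}

So $R_\xi$ adds $\kappa$ branches to each earlier tree. If $p\in G$ and $\eta\in u^p$, then the nodes of $T_\eta$ of length at most $\delta^p$ are exactly the initial segments of members of $L^p_\eta$. If $q\leq p$, then any selector for $p$ extends to a selector for $q$; we call this {\em lifting} it.

\begin{lemma}\label{extend}
Let $p\in P_\xi$.
\begin{enumerate}
\item If $\eta\leq\xi$ and $q\leq p\restr\eta$ in $P_\eta$, there is $p'\leq p$ with $p'\restr\eta=q$.
\item There are extensions of $p$ with arbitrarily large height and with support containing any given small subset of $\xi$.
\item Suppose $\eta\in u^p$ and $q\leq p\restr\eta$ forces that $(L,\ell)\in V$ is a valid array extending $p(\eta)$. Then there is $p'\leq p$ with $p'\restr\eta\leq q$ and $p'(\eta)\leq(L,\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), pad $p(\zeta)$ to height $\delta^q$ for each $\zeta\in u^p\setminus\eta$, and lift its labels. Validity follows from (S2), by induction on $\zeta$. For (2), use (1) with $\eta=0$ to raise the height, and put a single node with empty label at each new coordinate.

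For (3), extend $q$ so that its support contains every coordinate occurring in the labels $\ell(x)$, and its height is at least the length of every node occurring in $L$ or in those labels. Each label then extends to a selector for $q$. Pad $L$, use these selectors as labels, and apply (1) with $\eta+1$.
\end{proof}

In particular $P_\eta$ is a complete suborder of $P_\xi$ for $\eta<\xi$. Call a selector $r$ for $p$ {\em full} if $r(\eta,\cdot)$ maps onto $L^p_\eta$ for every $\eta\in u^p$. Every selector extends to a full one. Let $D_\xi$ be the set of pairs $(p,r)$ with $p\in P_\xi$ and $r$ full for $p$, ordered coordinatewise.

A selector picks out nodes, the labels of those nodes pick out further nodes, and so on. To describe this, call a nonempty finite sequence of pairs $(\eta,i)$ a {\em path}. Given a selector $r$ for $p$, define
\[
r[\langle(\eta,i)\rangle]=r(\eta,i),\qquad r[(\eta,i)\cat\sigma]=\ell^p_\eta(r(\eta,i))[\sigma]
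\]
whenever the right side makes sense. Only a small set of paths have a value. If the last pair of $\sigma$ is $(\zeta,j)$, we say that $\sigma$ {\em ends at} $\zeta$; its value then lies in $L^p_\zeta$. Extending $p$ and $r$ extends $r[\sigma]$.

\begin{lemma}\label{closed}
Let $\langle(p_\nu,r_\nu):\nu<\lambda\rangle$ be descending in $D_\xi$, where $\lambda<\kappa$ is a limit ordinal. For each path $\sigma$ that eventually has a value, let $x_\sigma=\bigcup_\nu r_\nu[\sigma]$. The sequence has a lower bound $(p,r)$ with $u^p=\bigcup_\nu u^{p_\nu}$ and
\[
L^p_\eta=\{x_\sigma:\sigma\text{ ends at }\eta\}\quad\text{for }\eta\in u^p.
\]
\end{lemma}
\begin{proof}
Let $\delta^p=\sup_\nu\delta^{p_\nu}$, and define $u^p$ and $L^p_\eta$ as stated. If $\eta\in u^{p_\nu}$, then every $x\in L^p_\eta$ restricts to a member of $L^{p_\nu}_\eta$. Every member of $L^{p_\nu}_\eta$ arises this way, since $r_\nu$ is full.

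For $x=x_\sigma\in L^p_\eta$, let $\ell^p_\eta(x)$ be the coordinatewise union of the descending sequence of labels $\ell^{p_\nu}_\eta(x\restr\delta^{p_\nu})$. Its value at $(\zeta,j)$ is $x_{\sigma\cat(\zeta,j)}\in L^p_\zeta$, so it is a selector for $p\restr\eta$.

We verify validity by induction on $\eta$. The condition $p\restr\eta$ extends each $p_\nu\restr\eta$. The nodes of a finite subarray of $p(\eta)$ have distinct restrictions to $\delta^{p_\nu}$ for large $\nu$, so $p\restr\eta$ forces that subarray to be valid, by (S1) and (S2). Hence it forces $p(\eta)$ to be valid, by (S1).

Finally, the coordinatewise union of the $r_\nu$ is a selector for $p$, and we extend it to a full selector $r$.
\end{proof}

Thus $D_\xi$ is closed. By lifting selectors, the preimage in $D_\xi$ of a dense open subset of $P_\xi$ is dense and open, so $P_\xi$ is distributive. In particular $\kappa$ remains inaccessible, and all members of $R_\xi$ and all arrays over $R_\xi$ lie in $V$. Lemma~\ref{extend}(2) now shows that $D_\xi$ is dense in $P_\xi*\dot R_\xi$.

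\begin{lemma}\label{split}
Suppose $r$ is a selector for $p\in P_\xi$ and $r[\sigma]$ is defined. There are $q\leq p$ and selectors $r^0,r^1\leq r$ for $q$ with $r^0[\sigma]\neq r^1[\sigma]$.
\end{lemma}
\begin{proof}
We use induction on the length of $\sigma=(\eta,i)\cat\sigma'$, for all $\xi$ at once. By (S3) and Lemma~\ref{extend}(3), there is $p'\leq p$ in which $r(\eta,i)$ has distinct extensions $x^0,x^1\in L^{p'}_\eta$. If $\sigma'$ is empty, take $q=p'$ and lift $r$ in two ways.

Otherwise apply the induction hypothesis to $p'\restr\eta$, the label of $x^0$, and $\sigma'$. We get $q'\leq p'\restr\eta$ and two extensions of that label which give different values to $\sigma'$. Lift the label of $x^1$ to a selector $s^1$ for $q'$. One of the two extensions, call it $s^0$, satisfies $s^0[\sigma']\neq s^1[\sigma']$.

Pad $p'(\eta)$ to the height of $q'$, label the padded $x^e$ by $s^e$ for $e<2$, and lift the other labels. This array is forced to be valid by (S2). Complete it to $q\leq p'$ by Lemma~\ref{extend}(1), and let $r^e$ be a lift of $r$ sending $(\eta,i)$ to the padded $x^e$.
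\end{proof}

\begin{proposition}\label{suitable}
For $0<\xi<\kappa^+$, the poset $P_\xi$ forces that $R_\xi$ is suitable and duplicating.
\end{proposition}
\begin{proof}
The poset $D_\xi$ is closed and has size $\kappa$, and it is atomless by Lemma~\ref{split}. So it is equivalent to $\Add(\kappa,1)$. Since it is dense in $P_\xi*\dot R_\xi$, the poset $R_\xi$ is distributive and forces that $\kappa$ is weakly compact. Splitting the index set $\kappa$ into $\mu$ pieces of size $\kappa$ shows that $R_\xi\cong R_\xi^\mu$ for $0<\mu<\kappa$. Hence $R_\xi$ is suitable.

Splitting $\kappa$ into $\kappa$ pieces shows that $R_\xi$ is also isomorphic to the small-support product of $\kappa$ copies of itself. By density, any given $r\in R_\xi$ belongs to the generic filters on two of these copies. Hence $R_\xi$ is duplicating.
\end{proof}

\begin{proposition}\label{final}
Let $G$ be generic for $P=P_{\kappa^+}$, and let $G_\eta=G\cap P_\eta$.
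\begin{enumerate}
\item $P$ has the $\kappa^+$-chain condition, and it preserves cardinals and {\sf GCH}.
\item For $\eta<\kappa^+$, the model $V[G]$ contains a subset of $\Q_\eta$ that is fully generic over $V[G_\eta]$.
\item $T_0$ is a $\kappa$-Aronszajn tree in $V[G]$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), let $\langle p_\alpha:\alpha<\kappa^+\rangle$ be given. Since $|P_\eta|\leq\kappa$ for $\eta<\kappa^+$, pressing down on the ordinals of cofinality $\kappa$ gives $\alpha<\beta$ with $p_\alpha\restr\alpha=p_\beta\restr\beta$ and $p_\alpha\in P_\beta$. Then $p_\alpha\leq p_\beta\restr\beta$, and the two conditions are compatible by Lemma~\ref{extend}(1). The rest follows because $P$ is distributive and has size $\kappa^+$.

For (2), let $K$ consist of the valid arrays extended by $p(\eta)$ for some $p\in G$. It meets the required dense open sets by Lemma~\ref{extend}(3). Its small subsets have lower bounds in $K$ because the same is true of $G$.

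For (3), the tree $T_0$ has height $\kappa$ by Lemma~\ref{extend}(2). Suppose $p_0$ forces that $\dot b\in{}^\kappa2$ is a branch through $T_0$. We may assume $0\in u^{p_0}$.

Suppose $(p,r)\in D_{\kappa^+}$ with $p\leq p_0$, and $\sigma$ is a path ending at $0$ which has a value. Take $q,r^0,r^1$ from Lemma~\ref{split}, and extend $q$ to a condition $q'$ deciding $\dot b\restr\delta^q$. One of $r^0[\sigma]$ and $r^1[\sigma]$ differs from the decided node. Lifting the corresponding selector to a full one gives $(q',r')\leq(p,r)$ such that $q'$ forces $r'[\sigma]\not\subs\dot b$. This property passes to extensions of $(q',r')$.

Since $D_{\kappa^+}$ is closed, we can handle a small set of paths in this way at once. So there is a descending sequence $\langle(p_m,r_m):m<\omega\rangle$ in which $p_{m+1}$ forces $r_{m+1}[\sigma]\not\subs\dot b$ for every $\sigma$ that ends at $0$ and has a value at stage $m$. Let $(p,r)$ be the lower bound given by Lemma~\ref{closed}. Then $p$ forces that no member of $L^p_0$ is an initial segment of $\dot b$. But $p$ also forces that $L^p_0$ is a whole level of $T_0$, a contradiction.
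\end{proof}

\section{Conclusions}

It remains to choose the ground model and the schemes.

\begin{proof}[Proof of the Main Theorem]
Part (1) is Theorem~\ref{lower}.

For (2), begin with a weakly compact cardinal $\kappa$ in $L$, and force with the Easton support iteration adding a Cohen subset to each inaccessible cardinal up to and including $\kappa$. In the resulting model $V$, {\sf GCH} holds, and $\kappa$ is weakly compact and remains so after forcing with $\Add(\kappa,1)$; see \cite[\S3]{kunen}.

Define $P$ over $V$ as in Section~6, letting $\Q_0$ consist of all arrays. At a stage $\eta>0$, a bookkeeping function supplies a $P_\eta$-name for a coloring $c:[\kappa]^n\rightarrow\theta$ with $n\geq 2$ and $2\leq\theta<\kappa$. By Proposition~\ref{suitable}, we may let $\dot\Q_\eta$ name the scheme that Theorem~\ref{canon} provides for $c$ and $R_\eta$. By the chain condition, every such coloring in $V[G]$ lies in some $V[G_\xi]$ with $\xi<\kappa^+$. As $2^\kappa=\kappa^+$, the bookkeeping can be arranged to treat each of them at some stage.

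In $V[G]$, {\sf GCH} holds and $\kappa$ is inaccessible. It is not weakly compact, by Proposition~\ref{final}(3). By Proposition~\ref{final}(2) and Theorem~\ref{canon}, each coloring $c:[\kappa]^n\rightarrow\theta$ with $\theta<\kappa$ takes at most $t_n$ values on the $n$-element subsets of some set of size $\kappa$.

For (3), any $\kappa$ as in (2) satisfies $\kappa\rightarrow[\kappa]^2_\kappa$. So $\square(\kappa)$ fails by Rinot's theorem~\cite{rinot}, and this implies that $\kappa$ is weakly compact in $L$~\cite{acta}.
\end{proof}

We end with three problems that our methods leave open. Both halves of the proof use the fact that $\kappa$ is a strong limit, and the threshold may be different without that assumption.

\begin{question}
Can a regular uncountable $\kappa<2^{\aleph_0}$ satisfy $\kappa\rightarrow[\kappa]^n_\theta$ for some $n\geq2$ and finite $\theta$? If so, what is the least possible $\theta$ for each $n$?
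\end{question}

The ordinary relations $\kappa\rightarrow(\kappa)^n_2$ are equivalent for all $n\geq2$. Our iteration treats each exponent separately, and we do not know whether this is necessary.

\begin{question}
For inaccessible $\kappa$ and $n\geq2$, does $\kappa\rightarrow[\kappa]^n_{t_n+1}$ imply $\kappa\rightarrow[\kappa]^{n+1}_\kappa$?
\end{question}

Finally, the induction in Theorem~\ref{limit} uses weak compactness in generic extensions, so it does not settle the following.

\begin{question}
Does the conclusion of Theorem~\ref{hl} hold at every weakly compact cardinal?
\end{question}

\end{document}
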